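\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sG}{\mathscr{G}}

\begin{document}
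\title[Thick and thin points of the stochastic heat flow]{Thick and thin points of the critical two-dimensional stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the extreme local averages of the critical two-dimensional stochastic heat flow. Almost surely, the largest and the smallest mass of a ball of radius $\eps$ in a bounded domain are $\eps^2\exp(\pm(4+o(1))\sqrt{\log\eps^{-1}})$. For every $a\in[-4,4]$, the points at which the mass is $\eps^2\exp((a+o(1))\sqrt{\log\eps^{-1}})$ form a set of Hausdorff dimension $2-a^2/8$. The proof iterates a ratio decomposition that Tao \cite{Tao} used for the subcritical KPZ equation.
\end{abstract}

\maketitle

\section{Introduction and Main result}

\subsection{Main result}
Consider the stochastic heat equation on $\R^2$ with mollified noise of critical strength,
\begin{equation}\label{eq:she}
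\partial_t u^\delta=\tfrac12\Delta u^\delta+\beta_\delta u^\delta\xi_\delta,\qquad u^\delta(0,\cdot)=u_0,\qquad
\beta_\delta^2=\frac{2\pi}{\log\delta^{-1}}+\frac{\varrho}{(\log\delta^{-1})^2}.
\end{equation}
Here $\varrho\in\R$, and $u_0\ge0$ is bounded, continuous and not identically zero. The noise $\xi_\delta$ is the spatial convolution of a space-time white noise $\xi$ with $\delta^{-2}\phi(\cdot/\delta)$, where $\phi$ is a smooth radial probability density supported in $B(0,1/2)$.

Fix $t>0$. By a theorem of Tsai \cite{Tsai}, the fundamental solution of \eqref{eq:she} between times $0$ and $t$ converges in law as $\delta\to0$, for the vague topology of measures on $\R^2\times\R^2$. The limit is the \emph{critical stochastic heat flow} (SHF) of Caravenna, Sun and Zygouras \cite{CSZ23}, and every value of its parameter arises from some $\varrho$. The mean of the fundamental solution is the heat kernel, so $u^\delta(t,x)\,\dd x$ also converges in law. Its limit is a random measure $Z$ on $\R^2$, the flow at time $t$ started from $u_0$.

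The measure $Z$ has no density. We study it through the logarithm of its local averages,
\[
h_\eps(x)=\log\frac{Z(B(x,\eps))}{\pi\eps^2},\qquad
\cT_a=\Big\{x\in\R^2:\ \lim_{\eps\to0}\frac{h_\eps(x)}{\sqrt{\log\eps^{-1}}}=a\Big\}.
\]
Points of $\cT_a$ are called \emph{thick} if $a>0$ and \emph{thin} if $a<0$.

\begin{theorem}\label{thm:main}
Almost surely, the following hold for every nonempty bounded open set $O\subset\R^2$.
\begin{enumerate}
\item[(i)] The extreme local averages satisfy
\begin{equation}\label{eq:modulus}
\lim_{\eps\to0}\frac{\sup_{x\in O}h_\eps(x)}{\sqrt{\log\eps^{-1}}}=4,\qquad
\lim_{\eps\to0}\frac{\inf_{x\in O}h_\eps(x)}{\sqrt{\log\eps^{-1}}}=-4 .
\end{equation}
\item[(ii)] For all $a\in[-4,4]$, the set $\cT_a\cap O$ is nonempty and
\begin{equation}\label{eq:spectrum}
\dim_{\rm H}(\cT_a\cap O)=2-\frac{a^2}{8}.
\end{equation}
The set of $x\in O$ with $\limsup_{\eps\to0}|h_\eps(x)|/\sqrt{\log\eps^{-1}}\ge|a|$ has the same dimension.
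\end{enumerate}
\end{theorem}

A few comments may help to place the statement.

At a fixed point, $h_\eps(x)$ is only of order $\log\log\eps^{-1}$ \cite{GT}. Fluctuations of that size belong to the case $a=0$. The theorem shows that $\sqrt{\log\eps^{-1}}$ is the scale on which the flow has a nontrivial spectrum of Hausdorff dimensions.

The cases $a=\pm4$ give the modulus of continuity of $Z$ and a matching uniform lower bound on the mass of small balls. The constants do not depend on $t$, $\varrho$ or $u_0$.

Here is a heuristic for the constants. Put $\ell=\log\eps^{-1}$. If $h_\eps(x)$ had independent Gaussian increments of variance $\dd\ell/\ell$, then following the curve $a\sqrt\ell$ would cost $a^2/8$ per unit of $\ell$. The number of disjoint balls grows at rate $2$. Our task is to justify this picture on events of probability $e^{-c\ell}$, far outside the range of the known Gaussian approximations.

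The level sets at a single scale obey a different formula.

\begin{corollary}\label{co:level}
Let $0<a<4$, and let $\lambda\in(0,1)$ solve $a=2\sqrt\lambda\,(2-\log\lambda)$. Almost surely, for every $O$ as above and for either sign,
\[
\Big|\Big\{x\in O:\ \pm h_\eps(x)\ge a\sqrt{\log\eps^{-1}}\Big\}\Big|=\eps^{2\lambda(1-\log\lambda)+o(1)}\qquad\text{as }\eps\to0.
\]
\end{corollary}

The exponent equals $a^2/8-\frac12\lambda\log^2\lambda$. Counting boxes at one scale therefore overestimates the dimension in \eqref{eq:spectrum}.

\begin{remark}
The time $t$ is fixed throughout. We do not study exceptional times, lower order terms in \eqref{eq:modulus}, or the finer structure inside $\cT_0$.
\end{remark}

\subsection{Context}
The critical window in \eqref{eq:she} was found by Bertini and Cancrini \cite{BC}. Below it, the solution is asymptotically log-normal at each point \cite{CSZ17}. In that regime Tao \cite{Tao}, building on Chatterjee's work in higher dimensions \cite{Cha}, identified the limits of the mesoscopic averages of $\log u^\delta$.

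At criticality, the limit $Z$ has moments of all orders \cite{GQT} and is not a Gaussian multiplicative chaos \cite{CSZgmc}. Caravenna, Sun and Zygouras \cite{CSZ25} proved that it is singular and belongs to every negative H\"older space. The latter gives the uniform bound $h_\eps\le o(\log\eps^{-1})$.

Recent work on small balls concerns powers of $\log\eps^{-1}$ in the mass. Integer moments were estimated by Liu and Zygouras \cite{LZ}, and fractional moments in \cite{Hua,BTZ}. Liu and Xie \cite{LX} used moment comparison inequalities to treat negative moments and lower tails as well. Gu and Tsai \cite{GT} proved a central limit theorem for $h_\eps(x)$ by decoupling time blocks. Ganguly and Nam \cite{GN26} studied logarithmic intermittency.

The closest results to ours are due to Cosco, Nakajima and Zeitouni. They treat the maximum, over starting points, of the partition function of the lattice polymer, first in the subcritical regime \cite{CNZ25} and recently in the critical window \cite{CNZ26}. The comparison with a branching random walk of scale-dependent variance is theirs. The first limit in \eqref{eq:modulus} is an almost sure counterpart of their work for the continuum object, where the cutoff is removed before the ball shrinks. To our knowledge neither limit in \eqref{eq:modulus} was known for the SHF, and the results on the minimum, the dimension spectrum and the level sets are new.

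For the Gaussian free field, the dimension of the thick points was computed by Hu, Miller and Peres \cite{HMP}. Exponents like the one in Corollary~\ref{co:level} are familiar for Gaussian fields with scale-dependent variance \cite{BK,AO}.

\subsection{Sketch of proof}\label{s:sketch}
Write $\beta=\beta_\delta$. Apart from the convergence to $Z$, we use only that
\begin{equation}\label{eq:crit}
\big|2\pi\beta^{-2}-\log\delta^{-1}\big|\le C .
\end{equation}
Brownian scaling preserves this condition, so we take $t=1$.

Let $V_\delta=\delta^{-2}(\phi*\phi)(\cdot/\delta)$, and let $\rho_s$ be the heat kernel of $\frac12\Delta$. We write $\E$ for the expectation over the noise, $\EE_x$ for a Brownian motion started at $x$, and $\EE_{0,x}^{s,z}$ for a Brownian bridge from $(0,x)$ to $(s,z)$. For a time interval $I$, put
\[
\cE_I(B)=\exp\Big(\beta\int_I\xi_\delta(r,B_r)\,\dd r-\tfrac12\beta^2V_\delta(0)|I|\Big).
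\]
By the Feynman--Kac formula and time reversal, $u^\delta(1,x)\,\dd x$ has the same law as
\[
Z^\delta(\dd x)=\EE_x[\cE_{[0,1]}u_0(B_1)]\,\dd x .
\]
We will compare the local average of $Z^\delta$ at a scale close to $\sqrt s$ with
\[
A_s(x)=\EE_x[\cE_{[s,1]}u_0(B_1)]=\rho_s*f_s(x),\qquad f_s(z)=\EE[\cE_{[s,1]}u_0(B_1)\mid B_s=z].
\]
For $s'\le s$, the Markov property gives
\begin{equation}\label{eq:decomp}
\log A_{s'}(x)=\log A_s(x)+\log R,\qquad R=\int\EE_{0,x}^{s,z}[\cE_{[s',s]}]\,\mu(\dd z),
\end{equation}
where $\mu$ is the probability measure proportional to $\rho_s(z-x)f_s(z)\,\dd z$. This measure is independent of the noise in $[s',s]$.

The idea behind \eqref{eq:decomp} is that of \cite{Tao}: divide by the partition function of one time window, condition on that window, and treat the ratio as a weighted average of independent partition functions. We exchange the roles of the two windows and iterate. In \cite{Tao} the conditional mean and variance of the ratio suffice. We need its conditional large deviations, which come from three arguments.

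First, an explicit supersolution for the system of $p$ replicas bounds the moments of $R$, with the correct constant, for $p$ of order $\sqrt\ell$. This bounds the upper tail from above. Second, conditioning the noise in many short windows bounds the lower tail from below. Third, Ehrhard's inequality converts these two bounds into the remaining two. The result is Proposition~\ref{pr:ratio}. It needs only very weak regularity of $\mu$, so it can be applied at all points and scales. A counting argument over dyadic squares then finishes the proof.

\emph{Conventions.} We always send $\delta$ to zero first. An estimate ``for large $\ell$'' holds for every large $\ell$ and all $\delta\le\delta_0(\ell)$, and $o(1)$ refers to this iterated limit. The same applies to the generation $n$ below. Constants $c,C$ never depend on $\delta$, $\ell$ or $n$. We write $\cN$ for a standard normal variable and $\Phi$ for its distribution function.

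\section{Moment bounds}

\subsection{Higher moments}
For $z=(z_1,\dots,z_p)\in(\R^2)^p$, set $W(z)=\beta^2\sum_{i<j}V_\delta(z_i-z_j)$. For paths $B=(B^1,\dots,B^p)$, a Gaussian computation gives
\begin{equation}\label{eq:replica}
\E\prod_{i=1}^p\cE_I(B^i)=e^{\cI_I},\qquad \cI_I=\int_IW(B_r)\,\dd r\ge0 .
\end{equation}

\begin{lemma}\label{le:super}
There is $C_0\ge12$ with the following property. Let $p\ge2$ be an integer and $m\ge C_0p$. Call $\tau$ \emph{admissible} if $\delta^2\le\tau\le e^{-2m}/C_0$. There is a function $\Psi_\tau(z)$, smooth in $(\tau,z)$ and depending only on $\tau$ and the differences $z_i-z_j$, such that for admissible $\tau$,
\begin{gather}
(\tfrac12\Delta+W)\Psi_\tau\le24\,\partial_\tau\Psi_\tau,\qquad -z\cdot\nabla\Psi_\tau\le2\tau\partial_\tau\Psi_\tau,\label{eq:super}\\
0\le\tau\partial_\tau\log\Psi_\tau\le\Gamma:=\frac{p^2}{4m}\Big(1+\frac{C_0p}{m}\Big),\label{eq:dtau}\\
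1\le\Psi_\tau(z)\le\prod_{i<j}\Big(1+\frac{\tau}{|z_i-z_j|^2}\Big)^{1/m}.\label{eq:size}
\end{gather}
When $p=2$, we also have
\begin{equation}\label{eq:two}
\Psi_\tau(z)\le1+\log\Big(1+\frac{\tau}{|z_1-z_2|^2}\Big),\qquad\text{and}\qquad \beta^2\Psi_\tau(z)\le\frac{2\pi}m\ \text{ if }|z_1-z_2|\le\delta .
\end{equation}
\end{lemma}

The construction is in Appendix~\ref{ap:super}. In the next lemma, $\EE_z$ and $\EE_{0,x}^{s,z}$ refer to $p$ independent motions or bridges, and the bridges share the starting point $x$.

\begin{lemma}\label{le:mom}
In the setting of Lemma~\ref{le:super}, the following hold.
\begin{enumerate}
\item[(a)] If $r$ and $25r$ are admissible, then $\EE_z[e^{\cI_{[0,r]}}]\le\Psi_{25r}(z)$.
\item[(b)] If $\tau$ is admissible, then $\EE_z[e^{\cI_{[0,r]}}]\le e^{p^2r/\tau}\Psi_\tau(z)$ for all $r>0$.
\item[(c)] If $s'\le s$ and $Ms'$, $Ms$ are admissible, then
\[
\EE_{0,x}^{s,z}[e^{\cI_{[s',s]}}]\le(s/s')^{(1+24/M)\Gamma}\,\Psi_{Ms}(z).
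\]
\item[(d)] For admissible $\tau$, any probability measure $\mu$ on $\R^2$ and any $\alpha\ge1/4$,
\[
\int\Psi_\tau\,\dd\mu^{\otimes p}\le\Big[\sup_y\int\Big(1+\frac{\tau}{|z-y|^2}\Big)^\alpha\mu(\dd z)\Big]^{2p^2/m}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $24\Gamma\le p^2$. By It\^o's formula, \eqref{eq:super} and \eqref{eq:dtau}, the processes
\[
e^{\cI_{[0,t]}}\Psi_{25r-24t}(B_t)\quad(t\le r)\qquad\text{and}\qquad e^{\cI_{[0,t]}-p^2t/\tau}\Psi_\tau(B_t)
\]
are nonnegative local supermartingales. Since $\Psi\ge1$, this proves (a) and (b).

For (c), run the bridges backward from time $s$. At time $t$ the $i$th bridge has drift $-(z_i-x)/t$. With $\tau=Mt$, translation invariance and \eqref{eq:super} give
\[
\Big(-\partial_t+\tfrac12\Delta-\sum_i\frac{z_i-x}{t}\cdot\nabla_i+W\Big)\Psi_{Mt}\le(-M+24+2M)\,\partial_\tau\Psi_\tau\le\Big(1+\frac{24}M\Big)\frac\Gamma t\,\Psi_{Mt}.
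\]
The same supermartingale argument applies.

For (d), let $J\ge1$ be the supremum, and use \eqref{eq:size}. Since $p\le\alpha m$, H\"older's inequality bounds the integral over $z_p$ of the factors containing $z_p$ by $J^{(p-1)/(\alpha m)}$. Repeat with $z_{p-1},\dots,z_2$.
\end{proof}

\begin{remark}
Parts (b) and (d) with $m=C_0p$ and $\tau=e^{-2m}/C_0$ give $\E[Z([0,1]^2)^p]\le\exp(e^{Cp})$. This is the order of the lower bound of Ganguly and Nam \cite{GN25}.
\end{remark}

\subsection{Second moments}
Put $Y_I=\EE_0[\cE_I]$.

\begin{lemma}\label{le:var}
Fix $\Lambda>1$ and let $t=e^{-2\ell}$. Then $\ell\,\Var\,Y_{[t,\Lambda t]}\to\frac12\log\Lambda$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $M_r(x)=\EE_{(x,0)}[e^{\cI_{[0,r]}}]$, which increases with $r$. By \eqref{eq:replica} and the Markov property,
\begin{equation}\label{eq:varformula}
\Var\,Y_{[t,\Lambda t]}=\int_t^{\Lambda t}\!\!\int\rho_{2r}(x)\,\beta^2V_\delta(x)M_{\Lambda t-r}(x)\,\dd x\,\dd r .
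\end{equation}
Only $|x|\le\delta$ contributes, and there $\rho_{2r}(x)=(1+o(1))/(4\pi r)$. For such $x$, Lemma~\ref{le:mom}(a),(b) and \eqref{eq:two}, with $m=\ell-C$, give
\begin{equation}\label{eq:Mupper}
\beta^2M_{\Lambda t}(x)\le\frac{2\pi}{\ell-C},\qquad \beta^2M_r(x)\le e^{4r/t}\quad(r>0).
\end{equation}

For a lower bound, let $\zeta=\ell^2/t$ and $\hat M=\int_0^\infty\zeta e^{-\zeta r}M_r\,\dd r$. Duhamel's formula gives $\hat M=1+(\zeta-\Delta)^{-1}(\beta^2V_\delta\hat M)$. The resolvent kernel is $\frac1{2\pi}K_0(\sqrt\zeta|x|)$, and $K_0(r)\ge\log r^{-1}$. Hence the finite number $M_*=\inf_{|x|\le\delta}\hat M(x)$ satisfies
\[
M_*\ge1+M_*\frac{\beta^2}{2\pi}\log\frac1{2\delta\sqrt\zeta}.
\]
By \eqref{eq:crit}, $\beta^2M_*\ge2\pi/(\ell+\log\ell+C)$. By \eqref{eq:Mupper}, the times $r>t/\ell$ contribute at most $Ce^{-\ell}$ to $\beta^2\hat M(x)$. Thus $\beta^2M_r(x)=(2\pi+o(1))/\ell$, uniformly in $|x|\le\delta$ and $t/\ell\le r\le\Lambda t$. Insert this in \eqref{eq:varformula}, using \eqref{eq:Mupper} for smaller $r$.
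\end{proof}

\begin{lemma}\label{le:clt}
In the same setting, $\sqrt\ell\,(Y_{[t,\Lambda t]}-1)$ converges in law to a centered Gaussian of variance $\frac12\log\Lambda$.
\end{lemma}

This is a version of the quasi-critical central limit theorem of Caravenna, Cottini and Rossi \cite{CCR}. Appendix~\ref{ap:clt} gives a proof in our setting.

\subsection{Lower tails}
For a positive random variable $X$, define
\[
T_X(y)=\inf\{r:\ \Prob(\log X\le r)\ge\Phi(y)\},\qquad y\in\R .
\]
This function is nondecreasing, and $\log X$ has the law of $T_X(\cN)$. The following use of Ehrhard's inequality is borrowed from Paouris and Valettas \cite{PV}.

\begin{lemma}\label{le:convex}
Let $X=\int\cE_I(B)\,\pi(\dd B)$, where $\pi$ is a deterministic, finite, nonzero measure on paths. Then $T_X$ is convex. If also $\E X=1$ and $\E X^2\le K$, there is $y_0$ depending only on $K$ such that
\begin{equation}\label{eq:reflect}
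T_X(y)+T_X(2y_0-y)\ge-2\log2\qquad\text{for all }y .
\end{equation}
\end{lemma}

\begin{proof}
Expand $\xi$ in an orthonormal basis, and let $X_N$ be the conditional expectation of $X$ given the first $N$ coordinates. By H\"older's inequality, $\log X_N$ is a convex function on $\R^N$. Ehrhard's inequality \cite{Ehr} states that, for the standard Gaussian measure $\gamma$, convex sets $A,A'$ and $0<\theta<1$,
\[
\Phi^{-1}\big(\gamma(\theta A+(1-\theta)A')\big)\ge\theta\,\Phi^{-1}(\gamma(A))+(1-\theta)\,\Phi^{-1}(\gamma(A')).
\]
Applied to sublevel sets of $\log X_N$, it shows that $T_{X_N}$ is convex. Since $X_N\to X$ almost surely, $T_{X_N}\to T_X$ at the continuity points of $T_X$. Hence $T_X$ is convex.

The Paley--Zygmund inequality gives $\Prob(X\ge1/2)\ge1/(4K)$. So $T_X(y_0)\ge-\log2$ as soon as $\Phi(-y_0)<1/(4K)$, and \eqref{eq:reflect} follows by convexity.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
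The proof rests on four propositions. The first concerns the ratio in \eqref{eq:decomp}. Let $s=e^{-2\ell}$. We call a probability measure $\mu$ \emph{regular at $(s,x)$} if
\begin{equation}\label{eq:regular}
\sup_y\int\Big(\frac{\sqrt s}{|z-y|}\Big)^{1/2}\mu(\dd z)\le e^{o(\ell)},\qquad \mu\big(|z-x|>\ell\sqrt s\big)\le e^{-\ell^2/10}.
\end{equation}
Here $o(\ell)$ stands for a function of $\ell$ that is fixed in advance.

\begin{proposition}\label{pr:ratio}
Let $s'=s^{1+b}$ with $b=b(\ell)\in[0,1]$. Define $R$ by \eqref{eq:decomp}, with $\mu$ deterministic and regular at $(s,x)$. For every fixed $v>0$ and either sign,
\[
v\sqrt{\frac b{1+b}}-o(1)\le\pm\frac{T_R(\pm v\sqrt\ell)}{\sqrt\ell}\le v\sqrt b+o(1),
\]
uniformly in $x$ and $\mu$. Moreover $\E R^2\le C$.
\end{proposition}

By monotonicity of $T_R$, the same holds when $v=v(\ell)$ converges to a limit in $[0,\infty)$.

The other three propositions concern the limit $Z$. Fix an integer $K$. Let $\cD_n$ be the set of half-open dyadic squares of side $2^{-n}$ in $[-K,K)^2$, and let $x_Q$ be the center of $Q$. Set
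\[
s_n=n^44^{-n},\qquad \ell_n=\tfrac12\log s_n^{-1}\sim n\log2,\qquad H(Q)=\log\frac{Z(Q)}{|Q|}.
\]
We write $H_n(x)=H(Q)$ for $x\in Q\in\cD_n$.

\begin{proposition}\label{pr:osc}
Fix $\eta>0$ and $0<b\le1/2$. Almost surely, for all large $n$ and all $Q\in\cD_n$, we have $|H(Q)|\le n$ and
\begin{align}
|H(Q')-H(Q)|&\le\eta\sqrt{\ell_n}&&\text{if }Q'\in\cD_n,\ |x_{Q'}-x_Q|\le10\cdot2^{-n},\label{eq:neighbor}\\
|H(Q')-H(Q)|&\le4\sqrt{b\ell_n}&&\text{if }Q'\in\cD_k,\ Q'\subset Q,\ n\le k\le(1+b)n.\label{eq:descendant}
\end{align}
\end{proposition}

Given $b$ and an integer $J\ge1$, put $v_i=(1+b)^{i-J}$ and $n_i=\lfloor v_in\rfloor$ for $0\le i\le J$. Define the increments and their cumulative cost by
\[
D_i(x)=\frac{H_{n_{i+1}}(x)-H_{n_i}(x)}{\sqrt{\ell_n}},\qquad c_j(x)=\sum_{i<j}\frac{D_i(x)^2}{2b}.
\]
The function $c_j$ is constant on each square of $\cD_{n_j}$.

\begin{proposition}\label{pr:upper}
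Fix $\kappa,\eta>0$, $0<b\le1/2$ and $J$. Almost surely, for all large $n$ and all $1\le j\le J$, at most $2^{(2-\kappa+\eta)n_j}$ squares of $\cD_{n_j}$ satisfy $c_j>\kappa v_j$.
\end{proposition}

\begin{proposition}\label{pr:lower}
Fix $|a|<4$, $0<\eta<1$ and $0<b\le\eta/32$. Almost surely, for all large $n$ and all integers $n'$ with $|n'-(1+b)n|\le2$, every $Q\in\cD_n$ contains at least $2^{(2-a^2/8-\eta)(n'-n)}$ squares $Q'\in\cD_{n'}$ such that
\[
\Big|H(Q')-H(Q)-\frac{ab}2\sqrt{\ell_n}\Big|\le\eta b\sqrt{\ell_n}.
\]
\end{proposition}

We now deduce the theorem. Work on the event where Propositions~\ref{pr:osc}--\ref{pr:lower} hold for all rational parameters and all $K$, and choose $K$ with $\overline O\subset(-K,K)^2$. By Proposition~\ref{pr:osc}, every $H(Q)$ is finite.

Let $2^{1-n}\le\eps<2^{2-n}$, and let $x\in O$ lie in the closure of $Q\in\cD_n$. Then $B(x,\eps)$ contains $Q$ and is covered by a bounded number of squares as in \eqref{eq:neighbor}. Hence
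\begin{equation}\label{eq:balls}
h_\eps(x)=H(Q)+o(\sqrt n)\qquad\text{uniformly in }x,
\end{equation}
and it suffices to study squares.

\emph{Upper bounds.} Suppose that $c_j(x)\le\kappa v_j$ for all $j\le J$, and let $0<\gamma_0\le\dots\le\gamma_{J-1}$. We have
\[
|D_i|\le\frac{c_{i+1}-c_i}{\gamma_i}+\frac{b\gamma_i}2,\qquad b=\frac{v_{i+1}-v_i}{v_i}.
\]
Summation by parts, applied to the nonpositive sequence $c_j-\kappa v_j$, gives
\begin{equation}\label{eq:abel}
\frac{|H_n(x)-H_{n_0}(x)|}{\sqrt{\ell_n}}\le\frac{c_J(x)-\kappa}{\gamma_{J-1}}+\frac{\kappa v_0}{\gamma_0}+\sum_{i<J}\Big(\frac\kappa{\gamma_i}+\frac{\gamma_i}{2v_i}\Big)(v_{i+1}-v_i).
\end{equation}
For $\gamma_i=\sqrt{2\kappa v_i}$, the right side is at most
\[
\sqrt{\kappa v_0/2}+\sqrt{2\kappa}\,\big(1+\sqrt{1+b}\big)(1-\sqrt{v_0})\le(1+b)\sqrt{8\kappa}.
\]
If the assumption on $x$ holds for all large $n$, we may iterate the map $n\mapsto n_0$ and obtain
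\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\frac{|H_n(x)|}{\sqrt{\ell_n}}\le\frac{(1+b)\sqrt{8\kappa}}{1-\sqrt{v_0}}.
\end{equation}
The right side is close to $\sqrt{8\kappa}$ if we take $b$ small and then $J$ large.

When $\kappa>2+\eta$, Proposition~\ref{pr:upper} allows no exceptional squares, so \eqref{eq:limsup} holds uniformly in $x$. This proves
\begin{equation}\label{eq:unif}
\sup_x|H_n(x)|\le(4+o(1))\sqrt{\ell_n}.
\end{equation}
When $\kappa<2$, a point that violates \eqref{eq:limsup} lies in an exceptional square for infinitely many $n$. Covering by these squares shows that such points have dimension at most $2-\kappa+\eta$. Letting $\kappa\uparrow a^2/8$ and $\eta\downarrow0$ gives the upper bounds in (ii).

\emph{Lower bounds.} Let $a\in[-4,4]$. Choose rational triples $(a_j,\eta_j,b_j)$ that are allowed in Proposition~\ref{pr:lower} and converge to $(a,0,0)$. Put $N_{j+1}=\lfloor(1+b_j)N_j\rfloor$. By taking $N_1$ large and repeating each triple sufficiently often, we can arrange that $b_jN_j\to\infty$, and that Propositions~\ref{pr:osc} and~\ref{pr:lower} apply at generation $N_j$ with the $j$th triple.

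Start from a square of $\cD_{N_1}$ whose closure lies in $O$. In each retained square of $\cD_{N_j}$, retain the squares of $\cD_{N_{j+1}}$ given by Proposition~\ref{pr:lower}. Along any nested sequence $(Q_j)$ of retained squares,
\[
H(Q_{j+1})-H(Q_j)=(a+o(1))\big(\sqrt{\ell_{N_{j+1}}}-\sqrt{\ell_{N_j}}\big).
\]
Thus $H(Q_j)/\sqrt{\ell_{N_j}}\to a$. By \eqref{eq:descendant} and \eqref{eq:balls}, the limit point of $(Q_j)$ belongs to $\cT_a\cap O$.

Distribute a unit mass by splitting it equally among the retained squares at each step. A retained square of $\cD_{N_j}$ receives at most $2^{-(2-a^2/8-o(1))N_j}$. Since $N_{j+1}/N_j\to1$, the limit measure gives mass at most $r^{2-a^2/8-o(1)}$ to every ball of radius $r$. The mass distribution principle proves (ii). Part (i) follows from \eqref{eq:unif} and the fact that $\cT_{\pm4}\cap O\ne\emptyset$. \qed

\subsection{Proof of Proposition~\ref{pr:ratio}}
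Passing to subsequences, we may assume that $b$ converges. By translation invariance we take $x=0$.

\emph{Step 1: an upper bound on the upper tail.} Apply Lemma~\ref{le:mom}(c),(d) with $M=\ell$, $m=\ell-\log\ell$ and $\alpha=1/4$. The supremum in (d) is $e^{o(\ell)}$ by \eqref{eq:regular}, and $s/s'=e^{2b\ell}$. Therefore
\begin{equation}\label{eq:Rmom}
\E R^p\le\exp\big((b/2+o(1))p^2\big)\qquad\text{uniformly in integers }2\le p\le\ell^{2/3}.
\end{equation}
In particular $\E R^2\le C$. For fixed $k,y>0$, Markov's inequality with $p=\lceil k\sqrt\ell\rceil$ gives
\[
\Prob(\log R\ge y\sqrt\ell)\le\exp\big(-(ky-bk^2/2-o(1))\ell\big).
\]
Optimizing over $k$, we obtain
\begin{equation}\label{eq:step1}
T_R(v\sqrt\ell)\le(v\sqrt b+o(1))\sqrt\ell .
\end{equation}

\emph{Step 2: a lower bound on the lower tail.} We claim that
\begin{equation}\label{eq:step2}
T_R(-v\sqrt\ell)\le-\big(v\sqrt{b/(1+b)}-o(1)\big)\sqrt\ell .
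\end{equation}
If $b\to0$, this follows from \eqref{eq:step1} and monotonicity. Assume from now on that the limit of $b$ is positive.

Fix $q>0$ and $\Lambda>49$. Constants in this step may depend on both. Put $\sigma^2=\frac12\log(\Lambda/49)$ and $t_k=s'\Lambda^k$. Let $N$ be the largest integer with $t_N\le s/\ell^2$, so that $N\sim2b\ell/\log\Lambda$. For $0\le k<N$, define
\[
I_k=[7t_k,\,t_{k+1}/7],\qquad F_k=\Big\{Y_{I_k}-1\le-\frac{q\sigma^2}{\sqrt{(1+b)\ell}}\Big\},\qquad F=\bigcap_{k<N}F_k .
\]
The events $F_k$ are independent. Since $\frac12\log(7t_k)^{-1}\le(1+b)\ell$, Lemma~\ref{le:clt} gives
\begin{equation}\label{eq:PF}
\Prob(F_k)\ge\tfrac12\Phi(-q\sigma).
\end{equation}

Consider the path functional $\omega_k(B)=\E[\cE_{I_k}(B)\mid F_k]$. By \eqref{eq:PF}, $0\le\omega_k\le C$. If $G$ is a path functional with $|G|\le1$, then $\Var\,\EE_0[G\cE_{I_k}]\le\Var\,Y_{I_k}$, because $e^{\cI}-1\ge0$ in \eqref{eq:replica}. The Cauchy--Schwarz inequality and Lemma~\ref{le:var} then give $|\EE_0[G(\omega_k-1)]|\le C\ell^{-1/2}$. Hence $\EE_0|\omega_k-1|\le C\ell^{-1/2}$. Interpolating with the uniform bound, we find that under Wiener measure
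\begin{equation}\label{eq:omega}
\|\omega_k-1\|_{4/3}\le C\ell^{-3/8}.
\end{equation}

Let $X_k=B_{t_k}/\sqrt{t_k}$, which has the standard Gaussian law $\gamma$ on $\R^2$. Define operators on $L^2(\gamma)$ by
\[
S_k\psi(y)=\EE_0[\omega_k\psi(X_{k+1})\mid X_k=y],\qquad S\psi(y)=\EE_0[\psi(X_{k+1})\mid X_k=y].
\]
The Ornstein--Uhlenbeck operator $S$ is self-adjoint and fixes the constants. Its norm on their orthogonal complement is $\Lambda^{-1/2}\le1/2$. By the Markov property,
\[
\langle\varphi,(S_k-S)\psi\rangle=\EE_0\Big[(\omega_k-1)\;\EE_0[\varphi(X_k)\mid B_{7t_k}]\;\EE_0[\psi(X_{k+1})\mid B_{t_{k+1}/7}]\Big].
\]
Each conditional expectation here is an Ornstein--Uhlenbeck operator with correlation $7^{-1/2}$. By Nelson's theorem \cite{Nel}, such an operator is a contraction from $L^2(\gamma)$ to $L^8(\gamma)$. H\"older's inequality and \eqref{eq:omega} thus give $e_k:=\|S_k-S\|\le C\ell^{-3/8}$. Moreover,
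\[
-e_k\le m_k:=\langle1,(S_k-S)1\rangle=\E[Y_{I_k}-1\mid F_k]\le-\frac{q\sigma^2}{\sqrt{(1+b)\ell}}.
\]
Split $L^2(\gamma)$ into the constants and their complement. Once $e_k\le1/8$, we get
\begin{equation}\label{eq:norm}
\|S_k\|\le\left\|\begin{pmatrix}1+m_k&e_k\\ e_k&\frac12+e_k\end{pmatrix}\right\|\le1+m_k+4e_k^2\le1-\frac{q\sigma^2}{\sqrt{(1+b)\ell}}+C\ell^{-3/4}.
\end{equation}

Let $R_1$ be the contribution of $|z|\le\ell\sqrt s$ to $R$. The noises in disjoint time intervals are independent, so
\[
\E[R_1\mid F]=\langle1,S_0\cdots S_{N-1}\psi\rangle,\qquad \psi(y)=\int_{|z|\le\ell\sqrt s}\frac{\rho_{s-t_N}(z-\sqrt{t_N}\,y)}{\rho_s(z)}\,\mu(\dd z).
\]
The integrand is at most $2\exp(\sqrt{t_N}\,z\cdot y/s)$, and $\sqrt{t_N}|z|/s\le1$. Hence $\|\psi\|_{L^2(\gamma)}\le2e$. By \eqref{eq:PF} and \eqref{eq:norm}, given $\eta>0$ we can choose $\Lambda$ so large that, for large $\ell$,
\[
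\Prob(F)\ge e^{-(bq^2/2+\eta)\ell},\qquad \E[R_1\mid F]\le\exp\Big(-\Big(\frac{bq}{\sqrt{1+b}}-\eta\Big)\sqrt\ell\Big).
\]
Markov's inequality shows that $R_1\le2\E[R_1\mid F]$ with probability at least $\Prob(F)/2$. By \eqref{eq:regular}, $\Prob(R-R_1>e^{-\ell})\le e^{\ell-\ell^2/10}$, which is much smaller. Taking $q$ just below the limit of $v/\sqrt b$, and $\eta$ small, proves \eqref{eq:step2}.

\emph{Step 3: reflection.} Since $\E R=1$ and $\E R^2\le C$, inequality \eqref{eq:reflect} holds for $R$. For every $\eta>0$ and large $\ell$, it gives
\[
T_R(\pm v\sqrt\ell)\ge-2\log2-T_R\big((\mp v+\eta)\sqrt\ell\big).
\]
Inserting \eqref{eq:step2} and \eqref{eq:step1} yields the two remaining inequalities. \qed

\subsection{Proof of Proposition~\ref{pr:osc}}
We first reduce Propositions~\ref{pr:osc}--\ref{pr:lower} to statements about $Z^\delta$. Each asserts that an event involving the masses of finitely many squares occurs for all large $n$. Add to this event the requirement that $|H(Q)|\le k$ for each square $Q\in\cD_k$ involved. It is then a closed condition on those masses. The masses under $Z^\delta$ converge jointly in law, because $Z$ almost surely does not charge the boundaries of the squares.

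Call a sequence of events \emph{negligible} if their probabilities are at most $e^{-cn}$ for large $n$. By the portmanteau theorem and the Borel--Cantelli lemma, it suffices to prove each assertion for $Z^\delta$ outside a negligible event. For the rest of this section, $H$ is defined using $Z^\delta$.

Let $\sG_n$ be generated by the noise in $[s_n,1]$. For large $n$, these $\sigma$-algebras increase with $n$. Put $\bar H(Q)=\log A_{s_n}(x_Q)$ for $Q\in\cD_n$.

\begin{lemma}\label{le:regular}
There are events $\Omega_n\in\sG_n$ with negligible complements on which the following holds. Let $Q\in\cD_n$, $|x-x_Q|\le10\cdot2^{-n}$ and $s\in\{s_n,s_n+4^{-n}\}$. Then
\begin{equation}\label{eq:harnack}
|\bar H(Q)|\le o(n),\qquad \frac13\le\frac{\rho_s*f_{s_n}(x)}{A_{s_n}(x_Q)}\le3,
\end{equation}
and the probability measure proportional to $\rho_s(z-x)f_{s_n}(z)\,\dd z$ is regular at $(s,x)$. All error terms are deterministic and uniform.
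\end{lemma}

\begin{proof}
Write $f=f_{s_n}$ and $\ell=\ell_n$. Fix $p$, and use Lemma~\ref{le:mom}(b),(d) with $m=C_0p^2$, $\tau=e^{-2m}/C_0$ and $\alpha=1/4$. For every square $P$ of side $2^{-k}\le1$, this gives $\E(|P|^{-1}\int_Pf)^p\le C_p2^k$. Given $0<\eta<1$, take $p\ge5/\eta$. By a union bound, with probability at least $1-C_\eta4^{-n}$,
\begin{equation}\label{eq:crudeup}
\frac1{|P|}\int_Pf\le2^{\eta k}(1+|x_P|)\quad\text{for all $k\ge n$ and all dyadic $P\subset\R^2$ of side $2^{-k}$}.
\end{equation}

Next let $X=A_{s_n}(x_Q)/\rho_1*u_0(x_Q)$. The denominator is bounded above and below on $[-K,K]^2$. We have $\E X=1$, and $\E X^2\le C\ell$ by Lemma~\ref{le:mom}(b) and \eqref{eq:two}. With $y_1=2\sqrt{\log\ell}$, the Paley--Zygmund inequality gives $T_X(y_1)\ge-\log2$. Markov's inequality gives $T_X(y_1+1)\le C\log\ell$. By convexity, $T_X(-\ell^{2/3})\ge-C\ell^{2/3}\log\ell$. So with probability at least $1-C4^ne^{-\ell^{4/3}/2}$,
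\begin{equation}\label{eq:crudelow}
A_{s_n}(x_Q)\ge\exp(-\ell^{3/4})\qquad\text{for all }Q\in\cD_n .
\end{equation}
Let $\Omega_n$ be the event that \eqref{eq:crudeup} and \eqref{eq:crudelow} hold, with $\eta=\eta_n\to0$ so slowly that $\Prob(\Omega_n^c)\le2^{-n}$ for large $n$.

On $\Omega_n$, summing over squares of side $2^{-n}$ gives $\rho_{2s}*f(x)\le C2^{\eta n}$. Since $\rho_s(z)=2e^{-|z|^2/(4s)}\rho_{2s}(z)$, we obtain
\begin{equation}\label{eq:tail}
\rho_s*f(x)\le C2^{\eta n},\qquad \int_{|z-x|>(\ell-1)\sqrt s}\rho_s(z-x)f(z)\,\dd z\le e^{-\ell^2/5}.
\end{equation}
Also, $\rho_s(z-x)/\rho_{s_n}(z-x_Q)\to1$ uniformly on $|z-x_Q|\le2\ell\sqrt{s_n}$, because $\sqrt{s_n}=n^22^{-n}$. Together with \eqref{eq:crudelow}, these facts prove \eqref{eq:harnack} and the second condition in \eqref{eq:regular}.

For the first condition, use \eqref{eq:tail} where $|z-y|>2^{-n}$, and \eqref{eq:crudeup} on the smaller dyadic annuli around $y$. Uniformly in $y$,
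\[
\int\Big(\frac{\sqrt s}{|z-y|}\Big)^{1/2}\rho_s(z-x)f(z)\,\dd z\le Cn2^{\eta n}+\frac Cs\sum_{k\ge n}(2^k\sqrt s)^{1/2}2^{(\eta-2)k}\le C'n2^{\eta n}.
\]
It remains to divide by $\rho_s*f(x)\ge\frac13\exp(-\ell^{3/4})$.
\end{proof}

\begin{lemma}\label{le:compare}
For every $\eta>0$, $\max_{Q\in\cD_n}|H(Q)-\bar H(Q)|\le\eta\sqrt{\ell_n}$ outside a negligible event.
\end{lemma}

\begin{proof}
Condition on $\sG_n$ and work on $\Omega_n$. The conditional mean of $Z^\delta(Q)$ is $\int_QA_{s_n}$, which is within a factor $3$ of $|Q|A_{s_n}(x_Q)$. Let $X$ be $Z^\delta(Q)$ divided by this mean.

We have $|Q|^{-1}\mathbf 1_Q\le C\rho_{4^{-n}}(\cdot-x_Q)$. This Gaussian is the density at time $0$ of a Brownian motion started from $x_Q$ at time $-4^{-n}$. After shifting time by $4^{-n}$, Lemma~\ref{le:regular} therefore gives $X\le CR$. Here $R$ is as in Proposition~\ref{pr:ratio}, with $s=s_n+4^{-n}$ and $s'=4^{-n}$, so that $b\to0$.

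It follows that $X$ has bounded conditional second moment, and $T_X(v\sqrt{\ell_n})\le o(\sqrt{\ell_n})$ for each $v$. By \eqref{eq:reflect}, $T_X(-3\sqrt{\ell_n})\ge-o(\sqrt{\ell_n})$. Hence $|\log X|\le o(\sqrt{\ell_n})$, except with conditional probability $2\Phi(-3\sqrt{\ell_n})\le e^{-9\ell_n/2}$. There are only $e^{(2+o(1))\ell_n}$ squares.
\end{proof}

For $Q\in\cD_n$ and $Q'\in\cD_k$ with $Q'\subset Q$ and $n\le k\le7n/4$, define the $\sG_k$-measurable variable
\[
d(Q,Q')=\log\frac{A_{s_k}(x_{Q'})}{A_{s_n}(x_{Q'})}.
\]
Given $\sG_n$, on $\Omega_n$, it is the logarithm of a ratio covered by Proposition~\ref{pr:ratio}, with parameter $\ell_k/\ell_n-1$ in place of $b$. By the two lemmas, for every $\eta>0$ and outside a negligible event,
\begin{equation}\label{eq:Hd}
|H(Q')-H(Q)-d(Q,Q')|\le\eta\sqrt{\ell_n}\qquad\text{for all such pairs}.
\end{equation}
The lemmas also give $|H(Q)|\le n$ and \eqref{eq:neighbor}.

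Finally, let $k\le(1+b)n$. Proposition~\ref{pr:ratio} with $v=3$ shows that $|d(Q,Q')|\le(3\sqrt b+o(1))\sqrt{\ell_n}$, except with conditional probability $e^{-9\ell_n/2}$. Since $b\le1/2$, there are at most $e^{(3+o(1))\ell_n}$ pairs. A union bound and \eqref{eq:Hd} prove \eqref{eq:descendant}. \qed

\subsection{Proof of Proposition~\ref{pr:upper}}
We may assume that $\eta<\kappa$. For $Q_j\in\cD_{n_j}$ with ancestors $Q_i\in\cD_{n_i}$, write $d_i=d(Q_i,Q_{i+1})$. By Proposition~\ref{pr:ratio}, for each fixed $y\ge0$,
\begin{equation}\label{eq:condcost}
\Prob\big(d_i^2\ge2by\,\ell_{n_j}\mid\sG_{n_i}\big)\le e^{-(y-o(1))\ell_{n_j}}\qquad\text{on }\Omega_{n_i}.
\end{equation}
Put $\kappa'=\kappa-\eta/2$. By \eqref{eq:Hd} and the triangle inequality in $\R^j$, outside a negligible event every square with $c_j>\kappa v_j$ satisfies
\begin{equation}\label{eq:costly}
\sum_{i<j}d_i^2\ge2b\kappa'\ell_{n_j}.
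\end{equation}

Fix a small $\theta>0$. If \eqref{eq:costly} holds, there are $y_i\in\theta\mathbb Z\cap[0,\kappa']$ such that $\sum_iy_i\ge\kappa'-J\theta$ and $d_i^2\ge2by_i\ell_{n_j}$ for all $i$. The number of choices of $(y_i)$ does not depend on $n$. Apply \eqref{eq:condcost} successively for $i=j-1,\dots,0$, and then let $\theta\downarrow0$. The probability that \eqref{eq:costly} and all the events $\Omega_{n_i}$ occur is at most $2^{-(\kappa'-o(1))n_j}$.

There are $C4^{n_j}$ squares in $\cD_{n_j}$. By Markov's inequality, the event that more than $2^{(2-\kappa+\eta)n_j}$ of them satisfy \eqref{eq:costly} is negligible. \qed

\subsection{Proof of Proposition~\ref{pr:lower}}
We cut the range of scales into $J$ blocks and leave the first block unconstrained, as in Kistler's multiscale method \cite{Kis}. Put
\[
k_i=n+\lfloor i(n'-n)/J\rfloor,\qquad L=\frac{b\ell_n}J,\qquad w=\frac{b\sqrt{\ell_n}}J,\qquad \eta'=\frac\eta8 .
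\]
A square of $\cD_{k_i}$ contains $e^{(2+o(1))L}$ squares of $\cD_{k_{i+1}}$, which we call its children.

Let $P'$ be a child of $P\in\cD_{k_i}$. Condition on $\sG_{k_i}$, work on $\Omega_{k_i}$, and write $d(P,P')=\log R$. The parameter of this ratio tends to $b_i=(b/J)/(1+ib/J)$. Both $b_i$ and $b_i/(1+b_i)$ lie between $b/(J(1+b))$ and $b/J$. Proposition~\ref{pr:ratio} therefore gives
\[
|T_R(v\sqrt L)-vw|\le(2b+o(1))w\qquad\text{for fixed }|v|\le3 .
\]
Since $2b\le\eta'/2$, it follows that
\begin{equation}\label{eq:window}
\Prob\big(|\log R-aw/2|\le2\eta'w\mid\sG_{k_i}\big)\ge\Prob\big(|\cN/\sqrt L-a/2|\le\eta'\big)\ge e^{-(a^2/8+o(1))L}.
\end{equation}

To obtain independence, write $(s,\ell)=(s_{k_i},\ell_{k_i})$. Let $R^\circ$ be the contribution to $R$ of the paths that stay in $B(x_{P'},2\ell\sqrt s)$ up to time $s$. By \eqref{eq:regular} and the Gaussian tail of the maximum of a bridge, $\E[R-R^\circ\mid\sG_{k_i}]\le Ce^{-\ell^2/10}$. Hence $0\le R-R^\circ\le e^{-\ell}$, except with conditional probability $e^{-c\ell^2}$.

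Call $P'$ \emph{successful} if $|\log R^\circ-aw/2|\le3\eta'w$. By \eqref{eq:window}, this has conditional probability at least $\pi_n=e^{-(a^2/8+o(1))L}$. Outside a negligible event, all successful children satisfy
\begin{equation}\label{eq:success}
|d(P,P')-aw/2|\le4\eta'w .
\end{equation}
Given $\sG_{k_i}$, success depends only on the white noise within distance $Cn^32^{-k_i}$ of $P$.

Fix $Q\in\cD_n$. Let $\cP_1$ consist of all its children, and let $\cP_{i+1}$ consist of the successful children of the members of $\cP_i$. The family $\cP_i$ is $\sG_{k_i}$-measurable. It contains a subfamily of at least $cn^{-6}|\cP_i|$ squares whose regions of dependence are disjoint.

On this subfamily, the fractions of successful children are conditionally independent. They lie in $[0,1]$, and on $\Omega_{k_i}$ their conditional means are at least $\pi_n$. By the Chernoff bound, their sum is at least $\frac c2n^{-6}|\cP_i|\pi_n$, except with conditional probability $\exp(-\frac c8n^{-6}|\cP_i|\pi_n)$.

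Now $|\cP_1|=e^{(2+o(1))L}$ and $a^2/8<2$. By induction on $i$, these failure probabilities are at most $\exp(-e^{c'n})$, and
\[
|\cP_{i+1}|\ge e^{(2-a^2/8-o(1))L}|\cP_i|\ge|\cP_i| .
\]
After a union bound over $Q$, we get $|\cP_J|\ge2^{(2-a^2/8-\eta)(n'-n)}$ for all $Q$, outside a negligible event.

It remains to add the increments along the ancestors of $Q'\in\cP_J$. By \eqref{eq:descendant}, the first block contributes at most $5\sqrt{b\ell_n/J}$ in absolute value. Choose $J$ so large that this quantity plus $|a|w/2$ is at most $\eta'b\sqrt{\ell_n}$. For the other blocks, use \eqref{eq:success} and \eqref{eq:Hd}. Then $H(Q')-H(Q)$ is within $6\eta'b\sqrt{\ell_n}$ of $ab\sqrt{\ell_n}/2$. \qed

\section{Proof of Corollary~\ref{co:level}}
We return to the limit $Z$. Both $a=2\sqrt\lambda(2-\log\lambda)$ and $I(\lambda)=2\lambda(1-\log\lambda)$ are continuous and strictly increasing functions of $\lambda\in(0,1)$. By \eqref{eq:balls}, it suffices to count squares of $\cD_n$.

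For the upper bound, take $\kappa>2$. By Proposition~\ref{pr:upper}, inequality \eqref{eq:abel} holds for all $x$ when $n$ is large. Use it with $\gamma_i=2\sqrt{v_i\wedge\lambda}$, and note that $|H_{n_0}|\le5\sqrt{v_0\ell_n}$ by \eqref{eq:unif}. As $\kappa\downarrow2$, $b\to0$ and $v_0\to0$, the sum in \eqref{eq:abel} tends to
\[
\int_0^1\Big(\frac1{\sqrt{v\wedge\lambda}}+\frac{\sqrt{v\wedge\lambda}}v\Big)\dd v=3\sqrt\lambda+\frac1{\sqrt\lambda}-\sqrt\lambda\log\lambda .
\]
Given $\eta>0$, we can therefore choose the parameters so that, for large $n$ and all $x$,
\[
\frac{|H_n(x)|}{\sqrt{\ell_n}}\le\frac{c_J(x)}{2\sqrt\lambda}+3\sqrt\lambda-\sqrt\lambda\log\lambda+\eta=a+\frac{c_J(x)-I(\lambda)}{2\sqrt\lambda}+\eta .
\]
Thus $|H_n(x)|\ge(a-\eta)\sqrt{\ell_n}$ forces $c_J(x)>I(\lambda)-4\eta$. By Proposition~\ref{pr:upper}, this happens on at most $2^{(2-I(\lambda)+6\eta)n}$ squares. Each has area $4^{-n}$, which gives the upper bound.

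For the lower bound, let $g(v)=4\min(1,\sqrt{\lambda/v})$. Then
\begin{equation}\label{eq:profile}
\int_0^1\frac{g(v)}{2\sqrt v}\,\dd v=a,\qquad \int_0^1\frac{g(v)^2}8\,\dd v=I(\lambda).
\end{equation}
Start from a square of $\cD_{n_0}$ inside $O$. Between generations $n_i$ and $n_{i+1}$, apply Proposition~\ref{pr:lower} with a rational $a_i\in(-4,4)$ within $\eta$ of $\pm g(v_i)$. We obtain a family of squares of $\cD_n$ whose cardinality has binary logarithm at least
\[
n\sum_{i<J}\Big(2-\frac{a_i^2}8-\eta\Big)(v_{i+1}-v_i)-C .
\]
On each of them, $H/\sqrt{\ell_n}$ is within $5\sqrt{v_0}+3\eta+o(1)$ of $\sum_{i<J}a_i(v_{i+1}-v_i)/(2\sqrt{v_i})$. By \eqref{eq:profile}, the two sums tend to $2-I(\lambda)$ and $\pm a$ as $\eta,b,v_0\to0$. Apply this with a slightly larger $\lambda$ and use the continuity of $I$. \qed

\appendix
\section{Proof of Lemma~\ref{le:super}}\label{ap:super}
We start from a product of two-body functions, which is the classical Jastrow ansatz. It leaves error terms involving three particles, and we absorb them with a three-body factor. A similar use of three-particle functions appears in many-particle Hardy inequalities \cite{HHLT}.

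Define
\[
\chi(r)=\frac12\log\Big(1+\frac\tau{r^2}\Big),\qquad w(r)=-\chi'(r)=\frac\tau{r(\tau+r^2)}.
\]
The function $w$ is decreasing, $w(r)\le1/r$, and $w(r)\le8w(2r)$. Put
\[
r_{ij}=(|z_i-z_j|^2+\delta^2)^{1/2},\qquad w_{ij}=w(r_{ij}),\qquad S_{ijk}=r_{ij}+r_{ik}+r_{jk},
\]
and
\[
U(x)=\int V_\delta(y)\log\frac1{|x-y|}\,\dd y+\frac12\log(\tau+|x|^2),\qquad F=1+\frac Um .
\]
With $\nu=C_1/m^2$, where $C_1$ is chosen below, our function is
\[
\Psi_\tau(z)=\prod_{i<j}F(z_i-z_j)\prod_{i<j<k}e^{\nu\chi(S_{ijk})}.
\]

\emph{The two-body factor.} Since $V_\delta$ is radial, Newton's theorem lets us replace $|x-y|$ by $\max(|x|,|y|)$ in the definition of $U$. In particular, $U(x)=\chi(|x|)$ for $|x|\ge\delta$. Using $\tau\ge\delta^2$ for the remaining $x$, we get
\begin{equation}\label{eq:U}
\begin{gathered}
0\le U(x)\le\chi(|x|),\qquad |\nabla U(z_i-z_j)|\le C_2w_{ij},\\
-x\cdot\nabla U(x)\le\frac\tau{\tau+|x|^2}=2\tau\partial_\tau U(x).
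\end{gathered}
\end{equation}
For $|x|\le\delta$, we have $U(x)\le\log\delta^{-1}+\frac12\log\tau+C$. By \eqref{eq:crit} and admissibility, $\beta^2(m+U)\le2\pi$ on this ball if $C_0$ is large. This proves \eqref{eq:two}. It also gives
\begin{equation}\label{eq:twobody}
\Delta F+\beta^2V_\delta F=\frac1m\Big[\big(\beta^2(m+U)-2\pi\big)V_\delta+\frac{2\tau}{(\tau+|x|^2)^2}\Big]\le4\partial_\tau F .
\end{equation}

\emph{The three-body factor.} Fix a triple. Write $S=S_{ijk}$ and $\sigma=r_{ij}^{-1}+r_{ik}^{-1}+r_{jk}^{-1}$, so that $\sigma\ge9/S$. Differentiating in all the variables, we find $\Delta S\ge2\sigma$, $|\nabla_iS|\le2$ and $|\nabla S|^2\le12$. Hence
\begin{equation}\label{eq:threebody}
\begin{aligned}
\Delta[\chi(S)]&=-w(S)\Delta S+w(S)\Big(\frac1S+\frac{2S}{\tau+S^2}\Big)|\nabla S|^2\\
&\le-\frac23w(S)\sigma+48\,\partial_\tau\chi(S).
\end{aligned}
\end{equation}
If $r_{ij}\le r_{ik}$, the triangle inequality gives $S\le4r_{ik}$. Then $w_{ik}\le64w(S)$ and $w_{ij}\le\sigma$. So in all cases $w_{ij}w_{ik}\le64w(S)\sigma$.

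Let $\Sigma$ be the sum of $w_{ij}w_{ik}$ over ordered triples of distinct indices. Summing \eqref{eq:threebody}, we obtain
\begin{equation}\label{eq:gain}
\frac\nu2\sum_{i<j<k}\Delta[\chi(S_{ijk})]\le-\frac\nu{1152}\Sigma+24\nu\sum_{i<j<k}\partial_\tau\chi(S_{ijk}).
\end{equation}

\emph{The cross terms.} We have $\nabla_i\log\Psi=\sum_{j\ne i}g_{ij}+\nu G_i$, where
\[
g_{ij}=\frac{\nabla F}F(z_i-z_j),\qquad G_i=\sum_{\{j,k\}\not\ni i}\nabla_i[\chi(S_{ijk})].
\]
By \eqref{eq:U}, $|g_{ij}|\le C_2w_{ij}/m$. Fix any $l\ne i$. Each pair $\{j,k\}$ has a member different from $l$, and $w(S_{ijk})\le\min(w_{ij},w_{ik})$. Therefore
\begin{equation}\label{eq:Gi}
|G_i|\le2p\sum_{j\ne i,l}w_{ij}\qquad\text{for every }l\ne i .
\end{equation}

Now expand $\Delta\Psi/\Psi=\Delta\log\Psi+|\nabla\log\Psi|^2$. The terms $|g_{ij}|^2$ cancel, and we are left with
\[
\frac{(\frac12\Delta+W)\Psi}\Psi=\sum_{i<j}\frac{\Delta F+\beta^2V_\delta F}F(z_i-z_j)+\frac\nu2\sum_{i<j<k}\Delta[\chi(S_{ijk})]+\mathcal R,
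\]
where
\[
\mathcal R=\sum_i\Big(\frac12\sum_{\substack{j,k\ne i\\ j\ne k}}g_{ij}\cdot g_{ik}+\nu\sum_{l\ne i}g_{il}\cdot G_i+\frac{\nu^2}2|G_i|^2\Big).
\]
In the middle term, use \eqref{eq:Gi} with the same index $l$. In the last term, bound one factor $|G_i|$ by $2p\sum_{l\ne i}w_{il}$, and then do the same. This gives
\[
\mathcal R\le\Big(\frac{C_2^2}{2m^2}+\frac{2C_2\nu p}m+2\nu^2p^2\Big)\Sigma\le\Big(\frac{C_2^2}{2C_1}+\frac{2C_2}{C_0}+\frac{2C_1}{C_0^2}\Big)\nu\Sigma .
\]
Choose $C_1$, and then $C_0\ge C_1$, so large that the last bracket is at most $1/1152$. With \eqref{eq:twobody} and \eqref{eq:gain}, this proves the first inequality in \eqref{eq:super}.

\emph{The remaining bounds.} Since $z\cdot\nabla S\le S$,
\[
-z\cdot\nabla[\chi(S)]\le\frac\tau{\tau+S^2}=2\tau\partial_\tau\chi(S).
\]
Together with \eqref{eq:U}, this gives the second inequality in \eqref{eq:super}. It also gives
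\[
0\le\tau\partial_\tau\log\Psi\le\frac1{2m}\binom p2+\frac\nu2\binom p3\le\Gamma .
\]
Finally, $\chi(S_{ijk})\le\chi(|z_i-z_j|)$ and $\nu p\le1/m$. Hence $0\le\log\Psi\le\frac2m\sum_{i<j}\chi(|z_i-z_j|)$, which is \eqref{eq:size}. \qed

\section{Proof of Lemma~\ref{le:clt}}\label{ap:clt}
Let $I=[t,\Lambda t]$ and fix a large integer $k$. Cut $I$ into $k$ intervals $I_j=[t_j,(1+\theta)t_j]$, where $1+\theta=\Lambda^{1/k}$. The constants below do not depend on $k$, although the threshold for $\ell$ does.

The variable $Y_j=Y_{I_j}$ is the conditional expectation of $Y_I$ given the noise in $I_j$. The $Y_j$ are therefore independent, and $\sum_j(Y_j-1)$ is an orthogonal projection of $Y_I-1$. By Lemma~\ref{le:var},
\begin{equation}\label{eq:proj}
\ell\,\E\Big(Y_I-1-\sum_j(Y_j-1)\Big)^2=\ell\,\Var\,Y_I-\ell\sum_j\Var\,Y_j\to0 .
\end{equation}

We next bound the fourth moments. Apply Lemma~\ref{le:mom}(a),(d) with $m=\ell-C$, $\alpha=3/4$, $\mu(\dd z)=\rho_{t_j}(z)\,\dd z$ and $p=\lceil\theta^{-3/8}\sqrt\ell\rceil$. This gives
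\[
\E Y_j^p\le(1+C\theta^{3/4})^{2p^2/m}\le C .
\]
Since $y^p\ge\binom p4(y-1)_+^4$ for $y\ge0$, we obtain $\E(Y_j-1)_+^4\le C\theta^{3/2}\ell^{-2}$.

For the negative part, Lemma~\ref{le:var} and Chebyshev's inequality give $|T_{Y_j}(0)|+|T_{Y_j}(-1)|\le C\sqrt{\theta/\ell}$. By Lemma~\ref{le:convex}, $T_{Y_j}(y)\ge-C(1+|y|)\sqrt{\theta/\ell}$ for all $y$. Thus
\[
\E(1-Y_j)_+^4\le\E(\log Y_j)_-^4\le C\theta^2\ell^{-2}.
\]
Since $\theta\le C/k$, these bounds give $\ell^2\sum_j\E(Y_j-1)^4\le Ck^{-1/2}$ for large $\ell$. Let $k\to\infty$ sufficiently slowly. Lyapunov's central limit theorem, Lemma~\ref{le:var} and \eqref{eq:proj} complete the proof. \qed

\end{document}
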